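\documentclass[11pt]{amsart}
\usepackage{a4wide,enumerate,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hydrodynamic limit for Brownian hard spheres]{Hydrodynamic limit for
Brownian hard spheres in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A system of Brownian hard spheres in $\R^3$, driven by an external force field, is
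studied in the diffusive scaling at small but fixed volume fraction. The spheres
interact only through reflection at contact. For initial data close to local
equilibrium, the empirical density is shown to converge, with an algebraic rate, to the
solution of a nonlinear drift-diffusion equation whose nonlinearity is the pressure of
the hard-sphere gas. The density threshold is a numerical constant, and neither the force
nor the gradient of the profile has to be small. No spectral gap, ergodicity hypothesis,
or bound on the contact forces is assumed. The proof combines an $L^2$ version of the
relative entropy method for a killed process, a Hardy-type inequality for large clusters,
and an anisotropic cut-off of the macroscopic velocity near such clusters.
\end{abstract}

\maketitle


\section{Introduction}\label{sec.intro}

This paper is concerned with the macroscopic behavior of Brownian hard spheres, the basic
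model for colloidal suspensions and for diffusion with excluded volume \cite{BrCh12}.
We derive the macroscopic equation in three space dimensions at a volume fraction which
does not vanish in the limit.

The spheres have diameter one, and $L\gg1$ is the macroscopic length. The centers
$X_1,\ldots,X_N\in\R^3$, with $N$ of order $L^3$, solve
\begin{equation}\label{sde}
  dX_i=\sqrt2\,L\,dB_i+L\,E(t,X_i/L)\,dt+\sum_{j\ne i}(X_i-X_j)\,d\ell_{ij},
  \qquad |X_i-X_j|\ge1.
\end{equation}
Here, the $B_i$ are independent Brownian motions, $E$ is a given force field, and the
local times $\ell_{ij}=\ell_{ji}$ increase only when $|X_i-X_j|=1$. Thus, \eqref{sde} is a
normally reflected diffusion in
$\Omega_N=\{x\in(\R^3)^N:|x_i-x_j|>1\mbox{ for }i\neq j\}$; see \cite{Che93,SaTa86}.
We use only that its density $p$ is the variational solution to
\begin{equation}\label{fp}
  \frac{d}{dt}\int_{\Omega_N}\Phi\,p\,dx
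  =\sum_{i=1}^N\int_{\Omega_N}\big(LE(t,x_i/L)p-L^2\na_ip\big)\cdot\na_i\Phi\,dx,
  \quad\Phi\in H^1(\Omega_N).
\end{equation}
The local equilibrium hypothesis \cite{Spo91} predicts that the empirical density
$L^{-3}\sum_i\delta_{X_i/L}$ converges to the solution of
\begin{equation}\label{pde}
  \pa_t\rho=\Delta P(\rho)-\diver(\rho E)\quad\mbox{in }\R^3,\ t>0,
\end{equation}
where $P(\rho)=\rho+\frac{2\pi}{3}\rho^2+\cdots$ is the equilibrium pressure of the
hard-sphere gas. Let us recall what is known about this prediction.

{\em 1.\ One space dimension.} The limit for Brownian hard rods is due to Rost
\cite{Ros84}; see \cite{GNP23} for the large deviations. These works use the order of the
rods to map them to independent particles. Smooth repulsive potentials were treated by
Varadhan \cite{Var91}.

{\em 2.\ Pair potentials in several dimensions.} Spohn \cite{Spo86} studied the
equilibrium fluctuations at small activity. Uchiyama \cite{Uch00} derived the nonlinear
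diffusion equation conditionally on an a priori moment bound for the particle system.
A review can be found in \cite{FLR20}.

{\em 3.\ Hard spheres in several dimensions.} Bruna and Chapman \cite{BrCh12} obtained
\eqref{pde}, with $P$ truncated after the quadratic term, by matched asymptotic
expansions; also see \cite{BBC21}. These derivations are formal. We are not aware of a
proof of \eqref{pde} at any positive volume fraction.

The hard core causes three difficulties. First, the stress is carried by the
{\em boundary} of $\Omega_N$, and it is not controlled by the entropy. Second, spheres
may {\em jam}, and low density is no protection against this: locally jammed disk packings
of arbitrarily small density exist \cite{Kah12}, as do mechanically stable packings of
unequal spheres \cite{DeCo22}. Therefore, the local ergodicity and the spectral gap
behind the usual block estimates are not available. Third, a jammed shell of macroscopic
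size would {\em block the current}, although it contains only about $L^2$ spheres. An
entropy bound of order $o(L^3)$, as in Yau's method \cite{Yau91}, cannot exclude it.

We proceed in three steps. The first one is to reduce the entropy scale from $L^3$ to
$n\approx L^{1.01}$. The order $L^{d-2}$, $d\ge3$, was obtained for exclusion processes by
Jara and Menezes \cite{JaMe18}, and we borrow their use of lattice flows. The exchange of
two lattice sites is replaced by a motion in which one sphere slides through a slit
opened among the others. We work in $L^2$ and kill the process on configurations of
equilibrium probability less than $e^{-Cn}$. After that, only $O(n)$ spheres belong to
large clusters.

The second step is a Hardy-type inequality. It states that the presence of a large
cluster, jammed or not, costs an amount of Dirichlet energy which is almost of order one.
The reason is that in $\R^3$ the highest large cluster can always be taken apart from
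above. Since the Dirichlet form carries the factor $L^2$, errors of size $L^{1.98}$ are
then admissible whenever a large cluster is present.

This is not yet sufficient, since $n>L$ spheres may form a cluster of macroscopic length
and produce an error of order $nL>L^2$. In the third step, we cut off the macroscopic
velocity near the largest clusters. Its $i$th component is cut off on needles parallel to
the $i$th axis. The divergence of the modified field is then much smaller than its
gradient, and this yields the missing power of $L$.

Section \ref{sec.main} contains the precise statements. The equilibrium estimates, the
slit construction, and the Hardy-type inequality are established in Section
\ref{sec.aux}. The two theorems are shown in Sections \ref{sec.comp} and \ref{sec.hydro}.
Section \ref{sec.ext} describes variants and the limits of the method, and Appendix
\ref{sec.app} provides the required solutions to \eqref{pde}.


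\section{Main results}\label{sec.main}

A configuration is a finite set $X\subset\R^3$ whose points have mutual distances larger
than one, and $N=|X|$ may be random. Functions of $X$ are identified with symmetric
functions on the sets $\Omega_N$. The Gibbs measure $\nu$ with integrable activity $z>0$
has the density $(\Xi N!)^{-1}\prod_iz(x_i)$ on $\Omega_N$, $N\ge0$, where $\Xi$ is a
normalization constant. If $\sup z$ is small, its one-point density equals the Mayer series
\begin{equation}\label{mayer}
  z(x)\sum_{m\ge0}\frac1{m!}\int_{\R^{3m}}\varphi_m(y)\prod_{i=1}^mz(x+y_i)\,dy .
\end{equation}
The functions $\varphi_m$ do not depend on $z$, vanish unless $\max_i|y_i|\le m$, and
satisfy $\varphi_0=1$ and $\|\varphi_m\|_{L^1}\le m!\,(4\pi e/3)^m$ \cite{PoUe09,Rue69}.
For constant $z$, the series defines the density $R(z)=z+O(z^2)$, and the pressure is
given by $P(R(z))=\int_0^zR(\zeta)\zeta^{-1}d\zeta$.

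We introduce the chemical potential $\psi$ by $\rho=R(e^\psi)$. Then
$\na P(\rho)=\rho\na\psi$, and \eqref{pde} becomes
\begin{equation}\label{cont}
  \pa_t\rho+\diver\big(\rho(E-\na\psi)\big)=0 .
\end{equation}
Let $T>0$. We assume that $E$ and $\psi$ are smooth on $[0,T]\times\R^3$, that
\eqref{cont} holds, and that
\begin{align}
  &E,\ \pa_t\psi,\ \na\psi,\mbox{ and all their derivatives are bounded}, \label{hp.1}\\
  &e^{\psi}\le z_*,\qquad \psi(t,y)\le C-c|y|\quad\mbox{for some }C,c>0. \label{hp.2}
\end{align}
Let $\nu_t$ be the Gibbs measure with activity $z(x)=e^{\psi(t,x/L)}$, and let $\mu_t$ be
the law of the solution to \eqref{sde}. The initial law is supposed to satisfy
\begin{equation}\label{hp.3}
  \|d\mu_0/d\nu_0\|_{L^2(\nu_0)}\le\exp(L^{1.01}).
\end{equation}

\begin{theorem}[Comparison with local equilibrium]\label{thm.comp}
There is a numerical constant $z_*>0$ with the following property. Under hypotheses
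\eqref{cont}-\eqref{hp.3}, there exist $C_0$, $L_0>0$, depending only on $E$, $\psi$, and
$T$, such that for all $L\ge L_0$, $t\in[0,T]$, and all measurable sets $\mathcal A$ of
configurations,
$$
  \mu_t(\mathcal A)\le\exp\big(e^{C_0t}L^{1.01}\big)\,\nu_t(\mathcal A)^{1/2}
  +T\exp(-L^{1.01}).
$$
\end{theorem}

\begin{theorem}[Hydrodynamic limit]\label{thm.hydro}
In the situation of Theorem \ref{thm.comp}, let $\phi:\R^3\to\R$ be bounded, measurable,
and compactly supported. Then, for all sufficiently large $L$,
$$
  \sup_{0\le t\le T}\mu_t\bigg(\Big|\frac1{L^3}\sum_{x\in X}\phi\Big(\frac xL\Big)
  -\int_{\R^3}\phi(y)\rho(t,y)dy\Big|>L^{-0.99}\bigg)\le e^{-L}.
$$
\end{theorem}

\begin{remark}\label{rem.ex}\rm
Let $E$ be smooth and bounded with all its derivatives. Let $\rho^0=R(e^{\psi^0})$, where
$\psi^0\le C-c|y|$ and $\na\psi^0$ is bounded with all its derivatives. A solution
satisfying \eqref{hp.1}-\eqref{hp.2} exists whenever
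\begin{equation}\label{small}
  \sup\rho^0\cdot\exp\int_0^T\|(\diver E(t))_-\|_{L^\infty}dt\le R(z_*);
\end{equation}
see Appendix \ref{sec.app}. In particular, if $\diver E\ge0$ and
$\sup\rho^0\le R(z_*)$, then every $T$ is allowed. Compressing forces are covered as
long as the density stays below $R(z_*)$.

Hypothesis \eqref{hp.3} holds for $\mu_0=\nu_0$ and for $\nu_0$ conditioned on any event
of probability at least $e^{-L}$. Conditioning on the most probable value of $N$ gives
$N$ independent points with density proportional to $e^{\psi^0(x/L)}$, conditioned not
to overlap. The exponents are not optimized.
\qed
\end{remark}

Both theorems are deduced from an inequality at fixed time. We set
$$
  \beta(x)=L(E-\na\psi)(t,x/L),\qquad \cD(g)=\E\sum_{x\in X}|\na_xg|^2,
$$
where $\E$ is the expectation with respect to $\nu_t$. The letter $g$ always denotes a
function that is supported on a single set $\Omega_N$ and belongs to $H^1(\Omega_N,\nu_t)$.

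\begin{proposition}\label{prop.main}
There exists $C_0>0$ such that for all large $L$, all $t\in[0,T]$, and all
$n\in[L^{1.01},L^{1.015}]$, there is a function $0\le\kappa\le L^{C}(1+N)$ with
$\|\kappa\|_{L^2(\nu_t)}\le e^{-n}$ and
\begin{equation}\label{main}
  \E\Big[\sum_{x\in X}\beta(x)\cdot\na_xg^2-g^2\pa_t\log\nu_t\Big]
  \le2L^2\cD(g)+\E\big[(C_0n+\kappa)g^2\big]\quad\mbox{for all }g.
\end{equation}
The function $\kappa$ is jointly measurable in $(t,n,X)$.
\end{proposition}

The left-hand side of \eqref{main} is the production term in the evolution of
$\|d\mu_t/d\nu_t\|_{L^2(\nu_t)}^2$, and $\kappa$ will be the killing rate. To estimate the
production term, we replace $\beta$ by a vector field which is tangent to $\pa\Omega_N$
and integrate by parts, so that no contact forces appear. The resulting observable has
almost no linear part in the density because of \eqref{cont}. Up to the Dirichlet form,
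it is bounded by products of two block fluctuations, which are of order $n$, and by errors
due to large clusters, which are absorbed by the Hardy-type inequality.


\section{Auxiliary results}\label{sec.aux}

In this section, $t$ is fixed, $\nu=\nu_t$, and $L$ is large. We have $z\le z_*$,
$|\na\log z|\le C/L$, and $\int z\le CL^3$. Constants $C$ may depend on $E$, $\psi$, and
$T$, unless they are called universal. We put
$$
  K=\lceil\eps\log L\rceil,\qquad k=20K .
$$
The universal constant $\eps$ is fixed after Lemma \ref{lem.move}, and $z_*$ is then
chosen small, depending only on $\eps$. The notation $a\lesssim b$ means $a\le CK^Cb$.
A plain constant $C$ never hides a logarithm.

A {\em cell} is a cube of the grid $k\Z^3$. A {\em block} is a cube made of $8^m$ cells
for some integer $m$. All blocks have side less than $2L^{0.9}$, so $z$ varies on a
block at most by a factor of two. We fix a block side $\lambda_0\in[L^{0.9},2L^{0.9})$.

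The {\em $\varrho$-clusters} of a finite set are the components of the graph which joins
points at distance less than $\varrho$. A {\em big cluster} is a $12$-cluster with at least
$K$ points, and $N^*(X)$ is the number of points in big clusters. A configuration is
{\em sparse} if $N\le L^{3.001}$ and every axis-parallel cube of side $\lambda_0$ contains
at most $100z_*\lambda_0^3$ points. By the hard core, a unit cube always contains a bounded
number of points.

\subsection{Equilibrium estimates}\label{sec.eq}

Let $V(X)=\{x:\dist(x,X)>1\}$ be the vacant set. We write $X\pm x$ for adding or removing
a point, and $D_xW(X)=1_{V(X)}(x)(W(X+x)-W(X))$. A {\em field} is a function $h(x,X)$
which vanishes for $x\notin V(X)$. The definition of $\nu$ gives the
Georgii-Nguyen-Zessin identity
\begin{equation}\label{gnz}
  \E\sum_{x\in X}h(x,X-x)=\E\int h(x,X)z(x)dx .
\end{equation}
Consequently,
\begin{equation}\label{dual}
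  \E[\Phi\,\delta(h)]=\E\int h\,D_x\Phi\,z\,dx,\quad\mbox{where}\quad
  \delta(h)=\sum_{x\in X}h(x,X-x)-\int h(x,X)z(x)dx .
\end{equation}

By \eqref{gnz}, the correlation functions of $\nu$ are bounded by $\prod_iz(x_i)$. Hence,
\begin{equation}\label{poisson}
  \nu(|X\cap G|\ge j)\le\frac1{j!}\Big(\int_Gz\Big)^j,\qquad
  \nu(X\mbox{ is not sparse})\le e^{-L^2}.
\end{equation}
The second bound follows from the first one, applied to $\R^3$ and to the cubes of the
grid $\lambda_0\Z^3$. By Cayley's formula for spanning trees, the tuples
$(y_2,\ldots,y_j)$ which form a $12$-connected set together with a given point $y_1$ have
volume at most $(j-1)!\,C^{j-1}$, with universal $C$. Therefore, the size of the cluster
of a given point $x$ in $X\cup\{x\}$ has exponential tails. Summing over all families of
disjoint connected sets with at least $K$ points, we also find for small $z_*$ that
\begin{equation}\label{big}
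  \E e^{N^*}\le\exp\Big(CL^3\sum_{j\ge K}(Cz_*)^{j-1}\Big)\le2 .
\end{equation}

Let $\rho_L(t,x)$ be the one-point density of $\nu_t$. In \eqref{mayer}, each factor
$z(x+y_i)$ differs from $z(x)$ by at most $Cz_*m/L$. Applying $\pa_t$ or $L\na_x$ to the
$m$th term produces a sum of $m+1$ derivatives of $\psi$, each of which differs from its
value at $x/L$ by at most $Cm/L$. Summation over $m$ gives
\begin{equation}\label{lda}
  (\rho_L,\pa_t\rho_L,L\na\rho_L)(t,x)=(\rho,\pa_t\rho,\na\rho)(t,x/L)+O(z(x)/L).
\end{equation}

The next lemma is the generator approach to Stein's method for Gibbs processes
\cite{ScSt14}, combined with the concentration argument of \cite{Cha07}. Let $P_\tau$ be
the semigroup of the birth-and-death process in which points die at rate one, and new
points are proposed at rate $z(x)dx$ and accepted if they are vacant. It is reversible
with respect to $\nu$ and has the generator $W\mapsto-\delta(DW)$. A {\em weight} is a
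bounded function $w\ge0$ with $w(x)\le e^{|x-y|}w(y)$.

\begin{lemma}\label{lem.stein}
Let $|D_xW|\le w(x)$ for a weight $w$, and set $h_W(x,\cdot)=\int_0^\infty D_xP_\tau W\,d\tau$.
Then $W-\E W=\delta(h_W)$ and
$$
  |h_W(x,\cdot)|\le2w(x),\quad |D_yh_W(x,\cdot)|\le C\sqrt{w(x)w(y)},\quad
  \log\E e^{W-\E W}\le C\|w\|_{L^2}^2 .
$$
\end{lemma}

\begin{proof}
We run two copies of the process with the same proposals and lifetimes, and we let
$d=\sum_{x\in X\triangle X'}w(x)$. Passing through $X\cap X'$ shows that
$|W(X)-W(X')|\le d$. A point of $X\triangle X'$ dies at rate one, and a new one can only be
created within distance one of an existing one. Thus, if $4\pi ez_*/3\le1/2$, the mean of
$d$ decays at least like $e^{-\tau/2}$. This gives
\begin{equation}\label{contr}
  |D_xP_\tau W|\le e^{-\tau/2}w(x)
\end{equation}
and $P_\tau W\to\E W$, which proves the identity and the first bound. If $x,y\in V(X)$ and
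$|x-y|>1$, then $D_yh_W(x,X)$ is symmetric in $x$ and $y$, hence bounded by
$4\min\{w(x),w(y)\}$. If $|x-y|\le1$, it is bounded by $2w(x)$. The second bound follows.

Finally, let $\E W=0$ and $\theta\ge0$. By \eqref{dual} and \eqref{gnz},
$$
  \E[We^{\theta W}]\le\theta\,\E\int_{V(X)}w^2\big(e^{\theta W(X+x)}+e^{\theta W(X)}\big)z\,dx
  \le\theta\,\E\Big[e^{\theta W}\Big(\sum_{x\in X}w(x)^2+\int w^2\Big)\Big].
$$
Since $\sum_{x\in X}w(x)^2\le C\|w\|_{L^2}^2$, an integration in $\theta$ finishes the proof.
\end{proof}

We combine this lemma with a standard fact. If a random vector $Z$ satisfies
$\log\E e^{\zeta\cdot Z}\le\frac12\zeta^\top\Sigma\zeta$ for all $\zeta$, then integrating
$\zeta$ against a Gaussian gives
$\E e^{|Z|^2/(4\|\Sigma\|)}\le e^{\operatorname{tr}\Sigma/(2\|\Sigma\|)}$, and hence
\begin{equation}\label{quad}
  \nu\big(|Z|^2>2\operatorname{tr}\Sigma+4\|\Sigma\|u\big)\le e^{-u},\quad u\ge0.
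\end{equation}

\begin{lemma}[Sums over small clusters]\label{lem.sum}
Let $W=\sum_S\mathsf w(S)+\sum_{x\in X}a(x)$, where $S$ runs over the $2$-clusters with at
most $K$ points, $|\mathsf w(S)|\le A|S|^2$, and $|a|\le A$. Let $h=h_W$ and
$M[\phi]=\int\phi(x)h(x,X)dx$.
\begin{enumerate}[\rm (i)]
\item We have $|h|\lesssim A$ and $|D_yh(x,\cdot)|\lesssim Ae^{-|x-y|/(4K)}$. If $a=0$ and
$\mathsf w(S)=0$ whenever $S$ does not meet a set $G$, then
$|h(x,\cdot)|\lesssim Ae^{-\dist(x,G)/(2K)}$.
\item We have $|D_yM[\phi]|\lesssim A\|\phi\|_{L^\infty}$ and
$\log\E e^{M[\phi]-\E M[\phi]}\lesssim A^2\|\phi\|_{L^2}^2$.
\item If $A\le C$, $\|\phi\|_{L^2}\le1$, $\|\phi\|_{L^\infty}\le1/L$, and
$0\le\theta\le L^{0.6}$, then $\log\E e^{\theta(M[\phi]-\E M[\phi])}\le C\theta^2$.
\end{enumerate}
\end{lemma}

Part (iii) contains no logarithm. It is needed because $C_0$ enters a Gronwall argument.

\begin{proof}
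We write $W=\sum_{j\le K}\sum_{c\in\Z^3}W_{c,j}$, where $W_{c,j}$ collects the clusters of
size $j$ whose lexicographically first point lies in $c+[0,1)^3$. The terms $a(x)$ are
included in $W_{c,1}$. Then $|W_{c,j}|\le CAj^2$, and $W_{c,j}$ depends only on the points
within distance $2j+2$ of $c$. Lemma \ref{lem.stein} applies with
$w(x)=CAj^2e^{-|x-c|/j}$. For $h_j=\sum_ch_{W_{c,j}}$, we obtain
\begin{equation}\label{hj}
  |h_j|\le CAj^5,\qquad|D_yh_j(x,\cdot)|\le CAj^5e^{-|x-y|/(4j)}.
\end{equation}
This implies (i); for the last claim we sum only over those $c$ with
$\dist(c,G)\le2j+2$. Part (ii) follows from Lemma \ref{lem.stein}, since
$|\phi|*e^{-|\cdot|/(4K)}$ is a weight. We prove (iii) in two steps.

{\em Step 1: Variance.} Start the birth-and-death process from $X$ or $X+x$, where $X$ has
law $\nu$. At time $\tau$, it is contained in the union of $\{x\}$, $X$, and the proposals
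whose lifetimes have not expired. Apart from $x$, this union has $m$-point correlation
functions bounded by $(2z_*)^m$. By the tree count, $W_{c,j}$ is nonzero at time $\tau$ with
probability at most $C2^{-j}$. Taking the geometric mean with \eqref{contr}, we infer that
$\E|D_xP_\tau W_{c,j}|\le Cj^22^{-j/2}e^{-\tau/4-|x-c|/(2j)}$, so
$\E|h_j(x,\cdot)|\le Cj^52^{-j/2}$. Together with \eqref{dual}, \eqref{hj}, and Lemma
\ref{lem.stein}, this yields
$$
  |\Cov(h_j(x,\cdot),h_j(x',\cdot))|\le Cj^{13}\min\big\{2^{-j/2},e^{-|x-x'|/(8j)}\big\}.
$$
By Young's inequality, $\Var\int\phi h_j\le Cj^{16}2^{-j/4}$. Summing the standard
deviations gives $\Var M[\phi]\le C$.

{\em Step 2: Exponential moments.} Let $Z=M[\phi]-\E M[\phi]$ and
$\Gamma=\int h_Z(y,\cdot)D_yZ\,z(y)dy$. Then $|\Gamma|\lesssim1$ and $\E\Gamma=\Var Z\le C$.
By (i) and Lemma \ref{lem.stein}, applied to $h(x,\cdot)$, both $h_Z(y,\cdot)$ and $D_yZ$
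have the form $\int\phi(x)F(x,y,\cdot)dx$ with
$$
  |F|\lesssim e^{-|x-y|/(4K)},\qquad|D_{y'}F|\lesssim e^{-(|x-y|+|x-y'|)/(8K)}.
$$
The product rule gives $|D_{y'}\Gamma|\lesssim L^{-1}(|\phi|*e^{-|\cdot|/(8K)})(y')$, and
Lemma \ref{lem.stein} shows that $\nu(\Gamma>\E\Gamma+1)\le\exp(-L^{1.9})$. Since
$1\le\E e^{\theta Z}$ and $\E e^{2\theta Z}\le\exp(L^{1.3})$ by (ii), the Cauchy-Schwarz
inequality implies that $\E[\Gamma e^{\theta Z}]\le C\E e^{\theta Z}$. Moreover,
$\theta|D_yZ|\lesssim L^{-0.4}$ and $\int|h_ZD_yZ|dy\lesssim1$. Therefore,
$$
  \E[Ze^{\theta Z}]=\E\Big[e^{\theta Z}\int h_Z\big(e^{\theta D_yZ}-1\big)z\,dy\Big]
  \le\theta\,\E[(\Gamma+1)e^{\theta Z}]\le C\theta\,\E e^{\theta Z},
$$
and (iii) follows by integration.
\end{proof}

\subsection{Vector fields that are rigid on clusters}\label{sec.rigid}

We modify a vector field in such a way that touching spheres move together. A device of
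this kind appears in Mermin-Wagner arguments for hard cores \cite{Ric07}. Let
$\alpha\in C^2(\R^3;\R^3)$ have bounded second derivatives and satisfy $|\alpha|\le AL$,
$|\na\alpha|\le A$, where $1\le A\le L$. Let $S_x^\varrho$ be the $\varrho$-cluster of $x$,
let $\langle\cdot\rangle_S$ be the average over $S$, and define
$$
  v_x[\alpha]=\int_1^2\langle\alpha\rangle_{S_x^\varrho}\,d\varrho,\quad x\in X,
  \qquad\mbox{so that}\quad|v_x[\alpha]-\alpha(x)|\le2A|S_x^2|.
$$
For a $2$-cluster $S$, we set
\begin{align*}
  \mathsf w_\alpha(S)&=\int_1^2\sum_{\varrho\text{-clusters }S'\subset S}
  \Big(\langle\diver\alpha\rangle_{S'}
  +\langle\alpha\rangle_{S'}\cdot\sum_{x\in S'}\na\log z(x)\Big)d\varrho\\
  &\phantom{xx}{}+\sum_{\{x,y\}\subset S,\ |x-y|<2}
  \big(\langle\alpha\rangle_{S_x^{|x-y|}}-\langle\alpha\rangle_{S_y^{|x-y|}}\big)
  \cdot\frac{x-y}{|x-y|}.
\end{align*}
Then $|\mathsf w_\alpha(S)|\le CA|S|^2$. Let $\cV[\alpha]$ be the sum of
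$\mathsf w_\alpha(S)$ over all $2$-clusters and $W[\alpha]$ the sum over those with at most
$K$ points.

\begin{lemma}\label{lem.rigid}
For $\Phi\in W^{1,1}(\Omega_N,\nu)$, we have
$\E[v[\alpha]\cdot\na\Phi]=-\E[\Phi\,\cV[\alpha]]$. Furthermore, $|\E W[\alpha]|\le1$ and
\begin{equation}\label{mean}
  \big|\E h_{W[\alpha]}(x,\cdot)-z^{-1}\diver(\rho_L\alpha)(x)\big|
  \le C\big(\|\na^2\alpha\|_{L^\infty}+A/L\big)\quad\mbox{for a.e. }x.
\end{equation}
\end{lemma}

\begin{proof}
For a graph $\Gamma$ on the $N$ particles, let $p_\Gamma(X)$ be the length of the interval
of those $\varrho\in(1,2)$ for which $\Gamma$ is the $\varrho$-graph of $X$. It is a
Lipschitz function, and $v[\alpha]=\sum_\Gamma p_\Gamma v_\Gamma$, where $v_\Gamma$ averages
$\alpha$ over the components of $\Gamma$. The integral in $\mathsf w_\alpha$ comes from
$\sum_\Gamma p_\Gamma\nu^{-1}\diver(\nu v_\Gamma)$. For a.e.\ $X$, each distance
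$|x-y|\in(1,2)$ is the right endpoint of one interval and the left endpoint of the next
one, on which $x$ and $y$ move together. Hence, $\sum_\Gamma v_\Gamma\cdot\na p_\Gamma$ gives
the sum over pairs. This shows that $\nu^{-1}\diver(\nu v[\alpha])=\cV[\alpha]$.
No boundary term arises, since
\begin{equation}\label{tangent}
  |v_x[\alpha]-v_y[\alpha]|\le2\|\alpha\|_{L^\infty}(|x-y|-1).
\end{equation}
Indeed, the derivative along $v[\alpha]$ of a cut-off at distance $\sigma$ from contact is
bounded uniformly in $\sigma$ and tends to zero pointwise. In particular, $\E\cV[\alpha]=0$.

Let $U=\cV[\alpha]-W[\alpha]$. By the tree count, $\E|U|$ and $\E[1_{V(X)}(x)|U(X+x)|]$ are
at most $L^{-5}$ if $z_*$ is small. This proves the bound for $\E W[\alpha]$. For a test
function $\phi$, let $\Phi=\sum_{x\in X}\phi(x)$. Then \eqref{gnz} and \eqref{dual} give
$$
  \Cov(W[\alpha],\Phi)=\int\phi z\,\E h_{W[\alpha]}\,dx,\quad
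  |\Cov(U,\Phi)|\le2L^{-5}\int|\phi|z\,dx,\quad
  \Cov(\cV[\alpha],\Phi)=-\int\mathsf j\cdot\na\phi\,dx,
$$
where $\mathsf j=\rho_L\alpha+z\,\E F_x[\alpha]$ and
$F_x[\alpha]=1_{V(X)}(x)(v_x[\alpha](X+x)-\alpha(x))$. It remains to estimate the derivatives
of $z\,\E F_x[\alpha]$. Translating the configuration together with $x$, we find that
$$
  \pa_i\E F_x[\alpha]=\E F_x[\pa_i\alpha]+\Cov\Big(F_x[\alpha],\sum_{y\in X}\pa_i\log z(y)\Big).
$$
The exponential tails of the cluster size give $|\E F_x[\alpha]|\le CA$ and
$|\E F_x[\pa_i\alpha]|\le C\|\na^2\alpha\|_{L^\infty}$. By Lemma \ref{lem.stein}, the
covariance is at most $CL^{-1}\E\int|D_yF_x|dy$. If $m$ is the size of the $2$-cluster of
$x$ in $X\cup\{x,y\}$, then $|D_yF_x|\le4Am1_{\{|x-y|\le2m\}}$, and $m$ has exponential tails.
Hence, the covariance is at most $CA/L$, and \eqref{mean} follows.
\end{proof}

\subsection{Moving one sphere}\label{sec.move}

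We call the third coordinate $x_3$ the height, and we set $Y^{>\tau}=\{y\in Y:y_3>\tau\}$.
Given a configuration $Y$, a pair $(x,x')\in V(Y)^2$ is called {\em free} if
$|x-x'|\le10k$ and no big cluster of $Y^{>\tau}$, $\tau=\min\{x_3,x_3'\}$, is at distance
less than $6$ from the segment $[x,x']$. Nothing is required below the height $\tau$. Let
$$
  \cM(Y)=\iint_{(x,x')\text{ free}}|g(Y+x)-g(Y+x')|^2z(x)\,dx\,dx'.
$$

\begin{lemma}[Moving particle lemma]\label{lem.move}
There is a universal constant $C_*$, independent of $\eps$ and $z_*$, such that
$\E\cM\le C_*^K\cD(g)$.
\end{lemma}

\begin{proof}
By approximation and Fatou's lemma, we may assume that $g$ is smooth in $\Omega_N$.

{\em Step 1: Opening a slit.} For $(x,x')\in V(Y)^2$, let $U$ be the set of points that are
linked to $[x,x']$ by a chain in $Y^{>\tau}$ with steps less than $3$. We call the pair
simple if $|x-x'|\le11k$ and $|U|<K$. Let $e$ be a horizontal unit vector orthogonal to
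$x'-x$, depending only on $x'-x$. We join $Y+x$ to $Y+x'$ by five linear motions:
\begin{enumerate}[(a)]
\item raise $x$ and all points of $U$ by one;
\item move each $y\in U$ by $\operatorname{sign}((y-x)\cdot e)\,e$;
\item translate the distinguished sphere by $x'-x$;
\item reverse (b);
\item lower $U$ and the distinguished sphere by one.
\end{enumerate}
For almost all data, this path stays in $\Omega_N$. Indeed, the points of
$Y^{>\tau}\setminus U$ remain at distance at least $3-\sqrt2$ from the moving ones. The
distances to the points below $\tau$ increase during (a) and during the reversal of (e),
and in between, the heights differ by more than one. Motion (b) does not decrease any
distance among $U$ and the distinguished sphere, and it clears a slab of half-width one
around the vertical plane in which (c) takes place.

Fix $x'-x$, one of the five motions, and a time in it. The squared derivative of $g$ along
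the path is at most $CK^2\sum_y|\na_yg|^2$, summed over $U$ and the distinguished sphere.
If the indices of these particles and the signs in (b) are prescribed, the map from $Y+x$
to the current configuration is a translation in $\R^{3N}$, and it changes $\prod z$ at most
by a factor of two. Conversely, let the current configuration and one of these particles be
given. There are at most $CK^3$ choices for the distinguished sphere, which determines the
segment. The image of $U$ has fewer than $K$ points and is linked to the segment by steps
less than $6$. At most $CK$ points are that close to the segment, and each point has a
bounded number of neighbors. Exploring the neighbors one at a time leaves at most $C^K$
choices for $U$ and the signs. Integrating over the time and over $x'-x$, we obtain the
lemma with simple pairs in place of free pairs.

{\em Step 2: Free pairs.} Let $(x,x')$ be free and $O=\{p:\dist(p,Y^{>\tau})<6\}$. The
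components of $O$ correspond to the $12$-clusters of $Y^{>\tau}$. There are consecutive
points $x=p_0,p_1,\ldots,p_m=x'$ on the segment, with $m\le CK$ and
$p_1,\ldots,p_{m-1}\notin O$, such that each open piece $(p_i,p_{i+1})$ lies in $O$ or in its
complement. Put $x^0=x$, $x^m=x'$, and choose $x^i$, $0<i<m$, in the ball of radius $1/2$
around $p_i+(0,0,2)$. These points are vacant and not lower than $\tau$. A point of
$Y^{>\tau}$ within distance $3$ of $[x^i,x^{i+1}]$ is at distance less than $6$ from
$(p_i,p_{i+1})$. All such points belong to a single $12$-cluster, which is not big. Hence,
each pair $(x^i,x^{i+1})$ is simple. We write $g(Y+x)-g(Y+x')$ as a telescoping sum, apply
the Cauchy-Schwarz inequality, average over the $x^i$, and integrate over $(x,x')$. This
bounds $\cM(Y)$ by $CK^C$ times the corresponding integral over simple pairs.
\end{proof}

We now fix $\eps>0$ such that $C_*^K\le L^{0.005}$ for large $L$.

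The following observation is used twice. Let $\tau\ge-\infty$, and let $Q$ be a cell above
the height $\tau$ such that no big cluster of $Y^{>\tau}$ is at distance less than $6$ from
$Q$. Then
\begin{equation}\label{vac}
  |Q\cap V(Y)|\ge1 .
\end{equation}
Indeed, the components of $\{\dist(\cdot,Y^{>\tau})<6\}$ which meet $Q$ have diameter at
most $12K$. They cannot cover the concentric cube of side $k-6$, and the unit ball around
an uncovered point is vacant.

Next, we need a variant of the flow lemma of \cite{JaMe18}. The cells of a block form a
nearest-neighbor graph with edges $e=(e^-,e^+)$ and graph distance $d$. There is a linear
map $(q_Q)\mapsto(J_e)$ such that for all $(u_Q)$,
\begin{equation}\label{flow}
  \sum_Q(q_Q-\bar q)u_Q=\sum_eJ_e(u_{e^+}-u_{e^-}),\qquad
  |J_e|\le C\sum_Q\frac{|q_Q|}{(1+d(e,Q))^2},
\end{equation}
where $\bar q$ is the mean of $q$ and $C$ is universal. To see this, let $q^i$ be the average
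of $q$ over dyadic cubes with $8^i$ cells. On a dyadic cube $I$ with $8^{i+1}$ cells,
$q^i-q^{i+1}$ has mean zero and is bounded by $C8^{-i}\sum_I|q_Q|$. Averaging it successively
in the three coordinate directions represents it by a flow in $I$ of size
$C4^{-i}\sum_I|q_Q|$. The sum over $i$ satisfies \eqref{flow}. Since $(1+|x|)^{-4}$ is summable
over $\Z^3$, the choice $q=1_Q-1_{Q'}$ gives
\begin{equation}\label{resist}
  |u_Q-u_{Q'}|^2\le C\sum_e|u_{e^+}-u_{e^-}|^2 .
\end{equation}

\begin{lemma}[Transport within blocks]\label{lem.trans}
Let $\R^3$ be tiled by blocks of equal size, and let $h$ be a bounded field with
$\int_\Lambda h(x,Y)z\,dx=0$ for all blocks $\Lambda$ and all $Y$. Let $J(Y)$ be the flow
\eqref{flow} for $q_Q=\int_Qhz\,dx$, and set
$H(x,Y)=\sup_Q|h(\cdot,Y)|+\max_{e\ni Q}|J_e(Y)|/z(x)$ for $x\in Q$. Then
$|\E[g^2\delta(h)]|\le\frac12L^2\cD(g)+\E[g^2\cR]$, where
$$
  \cR=CK^C\Big(L^{-1.994}\sum_{x\in X}H(x,X-x)^2+N^*\max_{x\in X}H(x,X-x)\Big).
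$$
\end{lemma}

\begin{proof}
Fix $Y$ and let $\Phi(x)=g(Y+x)^2$ on $V=V(Y)$. A cell is good if no big cluster of $Y$ is at
distance less than $6$ from it. Let $u_Q$ be the mean of $\Phi$ over $Q\cap V$ if $Q$ is
good, and $u_Q=0$ otherwise. By \eqref{dual}, $\E[g^2\delta(h)]$ is the expectation of
$$
  \int h\Phi z\,dx=\sum_Q\int_Qh(\Phi-u_Q)z\,dx+\sum_eJ_e(u_{e^+}-u_{e^-}).
$$
By \eqref{vac}, the terms which involve only good cells are bounded by
$$
  C\iint\min\{H(x,Y),H(x',Y)\}\,|\Phi(x)-\Phi(x')|\,z(x)\,dx\,dx',
$$
where $x$ and $x'$ are vacant and lie in equal or adjacent good cells. Such pairs are free.
Factorizing $\Phi(x)-\Phi(x')$ and using Young's inequality, we obtain the bound
$L^{1.994}\cM(Y)+CK^3L^{-1.994}\int_VH^2\Phi z\,dx$. The remaining terms are at most
$C\int H\Phi z\,dx$, integrated over the vacant points within distance $4k$ of a big cluster
of $Y$. We take expectations and apply Lemma \ref{lem.move} and \eqref{gnz}. A big cluster
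of $X-x$ is contained in a big cluster of $X$, and at most $CK^3N^*$ points of $X$ are
within distance $4k$ of those.
\end{proof}

\subsection{A Hardy-type inequality for big clusters}\label{sec.hardy}

\begin{lemma}\label{lem.hardy}
If $z_*$ is sufficiently small, then
$$
  \E[g^21_{\{N^*>0\}}]\le L^{0.006}\cD(g)+L^{-5}\E g^2+L\,\E[g^21_{\{X\text{ not sparse}\}}].
$$
\end{lemma}

\begin{proof}
{\em Step 1: Weights.} An $m$-chain, $1\le m\le K$, is a sequence $\gamma$ of $|\gamma|=m$
distinct points of $X$ with steps less than $36$. Let $\tau(\gamma)$ be the height of its
lowest point. A big cluster contains a $K$-chain, because the vertices of a finite connected
graph can be ordered such that consecutive ones have graph distance at most three
\cite{Kar68}. We call $\gamma$ exposed if $X^{>\tau(\gamma)}$ contains no $K$-chain. With
$\Theta=e^{10/\eps}$, we define
$$
  \xi(\gamma,X)=\frac{\Theta^{|\gamma|}\,1_{\{\gamma\text{ exposed}\}}}
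  {\Theta^K+\sum_{\gamma':\,\tau(\gamma')\ge\tau(\gamma)}\Theta^{|\gamma'|}},\qquad
  \xi_m(X)=\sum_{|\gamma|=m}\xi(\gamma,X).
$$
If $N\le L^4$, then
\begin{equation}\label{xi}
  \frac12\,1_{\{N^*>0\}}\le\sum_{m=1}^K\xi_m\le C\log L,\qquad\xi_1\le\Theta L^{-6}.
\end{equation}
For the lower bound, let $\tau$ be the largest value of $\tau(\gamma)$ among the $K$-chains.
The chains with $\tau(\gamma)\ge\tau$ are exposed, the sum of their numerators is at least
$\Theta^K$, and their denominators are at most twice this sum. For the upper bound, we order
the chains by decreasing $\tau(\gamma)$ and compare the sum with an integral. There are at
most $NC^K$ chains, so the sum is at most $\log(1+NC^K)$. The last bound follows from
$\Theta^K\ge L^{10}$.

{\em Step 2: Removing the last point.} Let $m\ge2$, let $\gamma=(\gamma^-,x)$ be an exposed
$m$-chain of a sparse configuration $Y+x$, and let $y$ be the last point of $\gamma^-$. Since
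$\tau(\gamma^-)\ge\tau(\gamma)$, we have
\begin{equation}\label{mono}
  \xi(\gamma,Y+x)\le\Theta\,\xi(\gamma^-,Y).
\end{equation}
Moreover, $Y$ is sparse, and $x$ belongs to the set $G_y$ of points $x\in V(Y)$ such that
$|x-y|<36$ and $Y^{>x_3}$ has no big cluster.

Let $Q_y$ be the cell two cells above the one containing $y$, and let $\Lambda_y$ be the
block of side $\lambda_0$ whose cell with the smallest coordinates is $Q_y$. This block lies
above $G_y$. Let $T_y$ be the set of points of $\Lambda_y$ at distance at least $36$ from $Y$.
As $Y$ is sparse and $z_*$ is small, $|T_y|\ge\lambda_0^3/2$. If $G_y\ne\emptyset$, then
\eqref{vac} holds for all cells of $\Lambda_y$, all vacant pairs in equal or adjacent cells
of $\Lambda_y$ are free, and so are the vacant pairs in $G_y\times Q_y$. Let $u_Q$ be the mean
of $g(Y+\cdot)$ over $Q\cap V(Y)$. For $x\in G_y$ and $x'\in T_y\cap Q$, we write
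$$
  g(Y+x)=\big(g(Y+x)-u_{Q_y}\big)+\big(u_{Q_y}-u_Q\big)+\big(u_Q-g(Y+x')\big)+g(Y+x').
$$
We square, use \eqref{resist}, integrate over $x$, and average over $x'\in T_y$. With a
universal constant $C$, this gives
\begin{equation}\label{reloc}
  \int_{G_y}g(Y+x)^2z(x)dx\le C\cM(Y)+\frac C{\lambda_0^3}\int_{T_y}g(Y+x')^2z(x')dx' .
\end{equation}

{\em Step 3: Recursion.} Let $I_m=\E[\xi_mg^21_{\{X\text{ sparse}\}}]$. By \eqref{gnz} and
\eqref{mono}, $I_m$ is at most the expectation, over sparse $Y$, of
$\Theta\sum_{|\gamma^-|=m-1}\xi(\gamma^-,Y)$ times the left-hand side of \eqref{reloc}. The
term $\cM$ contributes at most $CL^{0.005}\log L\,\cD(g)$, by \eqref{xi} and Lemma
\ref{lem.move}. For the other term, we observe that adding $x'\in T_y$ creates exactly one
new chain, of length one. Thus, $\xi(\gamma^-,Y)\le2\xi(\gamma^-,Y+x')$. We apply \eqref{gnz}
in the variable $x'$. For given $X=Y+x'$ and $\gamma^-$, there are at most
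$100z_*\lambda_0^3+1$ choices of $x'\in X\cap\Lambda_y$. This term is therefore bounded by
$C\Theta z_*\E[\xi_{m-1}g^21_{\{N\le L^4\}}]$ with universal $C$. If $C\Theta z_*\le1/2$, we
arrive at
$$
  I_m\le\tfrac12I_{m-1}+C\log L\,\big(L^{0.005}\cD(g)+\E[g^21_{\{X\text{ not sparse}\}}]\big).
$$
Summing over $m=2,\ldots,K$ and using \eqref{xi} proves the lemma.
\end{proof}


\section{Proof of Theorem \ref{thm.comp}}\label{sec.comp}

Sections \ref{sec.cut}-\ref{sec.end} contain the proof of Proposition \ref{prop.main}.
A statement is said to hold {\em typically} if it holds outside an event of
$\nu$-probability at most $L^Ce^{-5n}$. By \eqref{hp.2}, \eqref{poisson}, and \eqref{big},
\begin{equation}\label{typ}
  \mbox{typically, $X$ is sparse, $N^*\le5n$, and $|x|\le L^3$ for all $x\in X$.}
\end{equation}

\subsection{The anisotropic cut-off}\label{sec.cut}

Recall that $|\beta|\le CL$, $|\na\beta|\le C$, and $|\na^2\beta|\le C/L$. We set
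$$
  s=L^{0.25},\qquad r=L^{0.29},\qquad A=CL/r=CL^{0.71}.
$$
A {\em label} $\omega$ is a finite set of cubes of the grid $r\Z^3$. For $i=1,2,3$, we place
at the center of each cube of $\omega$ a needle, namely a box of half-length $3r^2$ in
direction $i$ and $3r$ in the other directions. Let $1-\chi_i$ be the indicator function of
the union of these needles, mollified on the scale $r^2$ in direction $i$ and on the scale
$r$ in the other directions. Then $\chi_i=0$ near the cubes of $\omega$, $|\na\chi_i|\le C/r$,
and $|\na^2\chi_i|+|\pa_i\chi_i|\le C/r^2$. We define
$\beta_\omega=(\chi_i\beta_i)_{i=1}^3$ and $\alpha_\omega=\beta_\omega-\beta$, so that
\begin{equation}\label{needle}
  |\alpha_\omega|\le CL,\qquad|\na\alpha_\omega|+|\na\beta_\omega|\le A,\qquad
  |\diver\alpha_\omega|+|\na^2\alpha_\omega|\le CA/r .
\end{equation}
We tile $\R^3$ by blocks of side $\lambda_1\in[s,2s)$ and denote by $G_\omega$ the union of
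the blocks within distance $s$ of the support of $\alpha_\omega$. Then
$|G_\omega|\le C|\omega|r^4$.

For $\varrho\in(2,3)$, let $\omega(X,\varrho)$ be the set of cubes which contain a point of a
$\varrho$-cluster with more than $s$ points. Let $\pi_\omega(X)$ be the measure of
$\{\varrho\in(2,3):\omega(X,\varrho)=\omega\}$. Then $\sum_\omega\pi_\omega=1$, and
$\pi_\emptyset=1$ if $N^*=0$. Traversing a spanning tree shows that a cluster with $m>s$
points meets at most $C(1+m/r)\le Cm/s$ cubes. Hence,
\begin{equation}\label{label}
  \pi_\omega(X)>0\quad\mbox{implies that}\quad|\omega|\le CN^*/s,\quad
  |G_\omega|\le CN^*L^{0.91}.
\end{equation}
Furthermore, if $\pi_\omega(X)>0$, then $\beta_\omega$ vanishes near every $2$-cluster with more
than $s$ points. Consequently,
\begin{equation}\label{medium}
  |v_x[\beta_\omega]-\beta_\omega(x)|\le2sA\ \mbox{ for }x\in X,\qquad
  |\cV[\beta_\omega]-W[\beta_\omega]|\le CsAN^* .
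\end{equation}

We claim that the vector field $\tilde v=\sum_\omega\pi_\omega v[\beta_\omega]$ satisfies
\begin{equation}\label{ibp}
  \E[\tilde v\cdot\na g^2]
  =-\E\Big[g^2\Big(\sum_\omega\pi_\omega\cV[\beta_\omega]+O(sAN^*)\Big)\Big].
\end{equation}
To prove this, we write $\pi_\omega=\sum_\Gamma p_\Gamma1_{\Gamma,\omega}$, where $p_\Gamma$ is
defined as in the proof of Lemma \ref{lem.rigid}, now for $\varrho\in(2,3)$. The indicator
$1_{\Gamma,\omega}$ depends only on the positions of the particles in components of $\Gamma$
with more than $s$ vertices. Near a configuration with $p_\Gamma1_{\Gamma,\omega}>0$, the field
$v[\beta_\omega]$ does not move these particles. Thus, the indicator is never differentiated
when the distributional divergence of $p_\Gamma1_{\Gamma,\omega}v[\beta_\omega]$ is computed.
The derivatives of the $p_\Gamma$ add up to
$$
  \sum_{\{x,y\}\subset X,\ 2<|x-y|<3}\big(v[\beta_{\omega^-}]-v[\beta_{\omega^+}]\big)
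  \cdot\na|x-y|,
$$
where $\omega^\mp$ are the labels for $\varrho$ just below and just above $|x-y|$. They differ
only if $x$ belongs to a big cluster, and each term is $O(sA)$ by \eqref{medium}. Finally,
$\tilde v$ satisfies \eqref{tangent}, so there is no boundary term. This shows \eqref{ibp}.

We have $|\beta(x)-v_x[\beta_\omega]|\le CK$ unless $x$ lies in $G_\omega$ or in a big cluster,
and this difference is always at most $CL$. Moreover,
$\pa_t\log\nu_t=\sum_{x\in X}a(x)-\E\sum_{x\in X}a(x)$, where $a(x)=\pa_t\psi(t,x/L)$. Let $h_0$
and $h_\omega$ be the fields which Lemma \ref{lem.stein} associates to
$W[\beta]+\sum_{x\in X}a(x)$ and $W[\alpha_\omega]$, respectively. Young's inequality,
\eqref{label}-\eqref{ibp}, and Lemma \ref{lem.rigid} show that the left-hand side of
\eqref{main} is at most
\begin{equation}\label{split}
  \frac12L^2\cD(g)+C\,\E\Big[g^2\Big(1+\frac{K^2N}{L^2}+L^{0.96}N^*\Big)\Big]
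  -\E[g^2\delta(h_0)]-\E\Big[g^2\sum_\omega\pi_\omega\delta(h_\omega)\Big].
\end{equation}

The fields $h_0$ and $h_\omega$ have small means. By \eqref{dual}, the sum $\sum a(x)$
contributes $\pa_t\rho_L$ to $z\,\E h_0$. By \eqref{lda} and the macroscopic equation
\eqref{cont}, $\pa_t\rho_L+\diver(\rho_L\beta)=O(z/L)$. Hence, \eqref{mean} and \eqref{needle}
give
\begin{equation}\label{means}
  |\E h_0(x,\cdot)|\le C/L,\qquad|\E h_\omega(x,\cdot)|\le CA/r .
\end{equation}

\subsection{Block averages}

Let $h$ be a field as in Lemma \ref{lem.sum} with constant $A'$. We will take $h=h_0$,
$A'=C$ and $h=h_\omega$, $A'=CA$. For a block $\Lambda$, we put $z_\Lambda=\sup_\Lambda z$ and
$$
  M_\Lambda=M[1_\Lambda z/z_\Lambda],\qquad
  \delta_\Lambda=|X\cap\Lambda|-\int_{\Lambda\cap V}z,\qquad
  \bar h_\Lambda=\frac{\int_\Lambda hz}{\int_{\Lambda\cap V}z},
$$
with $0/0=0$. The field $\bar h$ equals $\bar h_\Lambda$ on $\Lambda\cap V$. Then
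$|\bar h|\lesssim A'$, and $h-\bar h$ has zero block integrals.

If $|\Lambda\cap V(X)|\ge|\Lambda|/2$, then $|\bar h_\Lambda|\le C|M_\Lambda|/|\Lambda|$, and
Lemma \ref{lem.sum} (ii) shows that
$|\bar h_\Lambda(X-x)-\bar h_\Lambda(X)|\lesssim A'/|\Lambda|$. Therefore,
\begin{equation}\label{rem1}
  |\delta(1_\Lambda\bar h)|\le C\frac{|M_\Lambda\delta_\Lambda|}{|\Lambda|}+CK^CA' .
\end{equation}
Otherwise, $\Lambda$ contains at least $|\Lambda|/10$ points, $\delta_\Lambda\ge|\Lambda|/20$, and
\begin{equation}\label{rem2}
  |\delta(1_\Lambda\bar h)|\lesssim A'|\Lambda|\lesssim A'\delta_\Lambda^2/|\Lambda| .
\end{equation}
We have $\E\delta_\Lambda=0$, and $D_x\delta_\Lambda$ is bounded and vanishes if
$\dist(x,\Lambda)>1$. Thus, for any $b$ blocks of a tiling, Lemmas \ref{lem.stein} and
\ref{lem.sum} (ii) and inequality \eqref{quad} give, with probability at least $1-2e^{-6n}$,
\begin{equation}\label{fluct}
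  \sum_\Lambda\frac{\delta_\Lambda^2}{|\Lambda|}\le C(b+n),\qquad
  \sum_\Lambda\frac{(M_\Lambda-\E M_\Lambda)^2}{|\Lambda|}\lesssim(A')^2(b+n).
\end{equation}

\subsection{The bulk term}

We consider $h=h_0$ and tile $\R^3$ by blocks of side $\lambda_0$. Let $G_0$ be the union of
the blocks which meet $\{|x|\le L^{1.001}\}$. Then $|G_0|\le CL^{3.003}$, and $G_0$ consists of
$b\le L^{0.31}$ blocks. We split
$$
  h_0=1_{\R^3\setminus G_0}h_0+1_{G_0}\bar h_0+1_{G_0}(h_0-\bar h_0).
$$
Since $\int_{\R^3\setminus G_0}z\le\exp(-cL^{0.001})$, estimate \eqref{poisson} shows that
typically $|X\setminus G_0|\le nL^{-0.0005}$. In that case,
$|\delta(1_{\R^3\setminus G_0}h_0)|\le n$.

For the second part, we apply Lemma \ref{lem.sum} (iii) with $\theta=\sqrt n$ and
$\phi=\sum_\Lambda\zeta_\Lambda|\Lambda|^{-1/2}1_\Lambda z/z_\Lambda$, where $\zeta$ runs through
a $\frac12$-net of the unit sphere of $\R^b$ with at most $5^b\le e^n$ elements. By
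\eqref{means}, $\sum_\Lambda(\E M_\Lambda)^2/|\Lambda|\le C|G_0|/L^2\le n$. We conclude that
typically
\begin{equation}\label{sharp}
  \sum_{\Lambda\subset G_0}M_\Lambda^2/|\Lambda|\le Cn .
\end{equation}
In a sparse configuration, \eqref{rem1} holds for all these blocks. Together with
\eqref{fluct} and \eqref{sharp}, it shows that typically $|\delta(1_{G_0}\bar h_0)|\le Cn$.

To the third part we apply Lemma \ref{lem.trans}. By \eqref{flow}, the flow through an edge
$e$ of $\Lambda$ satisfies
$$
  |J_e|/z_\Lambda\lesssim|M[\phi_e]|+\lambda_0|\bar h_\Lambda|,
$$
where $\phi_e$ is deterministic, supported in $\Lambda$, and bounded by $C(1+d(e,Q))^{-2}$ on
the cell $Q$. Hence, $\|\phi_e\|_{L^2}\lesssim1$ and $\|\phi_e\|_{L^1}\lesssim\lambda_0$, and
Schur's test gives $\|\sum_e\zeta_e\phi_e\|_{L^2}\lesssim\lambda_0|\zeta|$. Moreover,
$|\E M[\phi_e]|\le1$ by \eqref{means}. Lemma \ref{lem.sum} (ii) and \eqref{quad} imply that
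typically
$$
  \sum_eM[\phi_e]^2\lesssim|G_0|+\lambda_0^2n,\qquad\max_e|M[\phi_e]|\lesssim\sqrt n .
$$
By \eqref{sharp}, the terms $\lambda_0|\bar h_\Lambda|$ obey the same two bounds. Removing one
point from a sparse configuration changes $M[\phi_e]$ and $\lambda_0\bar h_\Lambda$ by an amount
$\lesssim1$. Thus, the error in Lemma \ref{lem.trans} typically satisfies
$$
  \cR\lesssim L^{-1.994}(L^{3.003}+L^{1.8}n)+n^{3/2}1_{\{N^*>0\}} .
$$
Since $n\ge L^{1.01}$, the first term is smaller than $n$ by a power of $L$. Altogether,
\begin{equation}\label{bulk}
  |\E[g^2\delta(h_0)]|\le\tfrac12L^2\cD(g)+\E[g^2\cR_0],\qquad
  \cR_0\le Cn+L^{1.6}1_{\{N^*>0\}}\ \mbox{ typically}.
\end{equation}

\subsection{The cut-off term}

Here we use the blocks of side $\lambda_1$. We define the field
$$
  \hat h(x,Y)=\sum_\omega\pi_\omega(Y)1_{G_\omega}(x)(h_\omega-\bar h_\omega)(x,Y).
$$
Since $\pi_\omega(X-x)=\pi_\omega(X)$ for all $\omega$ unless $x$ belongs to a big cluster,
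\begin{equation}\label{split2}
  \sum_\omega\pi_\omega\delta(h_\omega)
  =\sum_\omega\pi_\omega\delta(1_{\R^3\setminus G_\omega}h_\omega)
  +\sum_\omega\pi_\omega\delta(1_{G_\omega}\bar h_\omega)+\delta(\hat h)+O(K^CAN^*).
\end{equation}
By Lemma \ref{lem.sum} (i), $|h_\omega|\le L^{-10}$ outside $G_\omega$. Hence, the first sum on
the right-hand side is typically bounded by one.

In view of \eqref{label}, at most $(CL^9)^{Cn/s}\le e^n$ labels occur on the event
\eqref{typ}. For each of them, $G_\omega$ consists of $b\le CnL^{0.16}$ blocks, and
\eqref{means} gives
$$
  \sum_{\Lambda\subset G_\omega}\frac{(\E M_\Lambda)^2}{|\Lambda|}
  \le\frac{CA^2|G_\omega|}{r^2}\le CA^2nL^{0.33}.
$$
This is the place where the small divergence of $\alpha_\omega$ is needed. Typically,
\eqref{fluct} holds for all these labels at once. Then \eqref{rem1}, \eqref{rem2}, and the
Cauchy-Schwarz inequality yield
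$$
  |\delta(1_{G_\omega}\bar h_\omega)|\lesssim(A^2nL^{0.33})^{1/2}(nL^{0.16})^{1/2}+AnL^{0.16}
  \lesssim nL^{0.955}.
$$

To $\hat h$ we apply Lemma \ref{lem.trans}. By \eqref{flow},
$H(x,Y)\lesssim sA\sum_\omega\pi_\omega(Y)1_{G_\omega}(x)$, so the error satisfies
$$
  \cR\lesssim L^{-1.994}(sA)^2\Big(N^*+\sum_\omega\pi_\omega|G_\omega|\Big)+sAN^*
  \lesssim L^{0.96}N^* .
$$
All these errors vanish if $N^*=0$. We infer from \eqref{split2} that
\begin{equation}\label{cutoff}
  \Big|\E\Big[g^2\sum_\omega\pi_\omega\delta(h_\omega)\Big]\Big|
  \le\tfrac12L^2\cD(g)+\E[g^2\cR_1],\qquad
  \cR_1\lesssim nL^{0.96}1_{\{N^*>0\}}\ \mbox{ typically}.
\end{equation}

\subsection{The killing rate}\label{sec.end}

We insert \eqref{bulk} and \eqref{cutoff} into \eqref{split} and use $n\le L^{1.015}$. The
left-hand side of \eqref{main} is then at most $\frac32L^2\cD(g)+\E[g^2\cR_2]$, where $\cR_2$
does not depend on $g$ and typically
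$$
  \cR_2\le C_1n+L^{1.98}1_{\{N^*>0\}} .
$$
All fields and all functions $H$ above are bounded by a power of $L$. Hence,
$\cR_2\le L^C(1+N)$ for every configuration. We define
$$
  \kappa=\big(\cR_2-C_1n-L^{1.98}1_{\{N^*>0\}}\big)_++L^31_{\{X\text{ not sparse}\}},
$$
which is measurable in $(t,n,X)$ by construction. Lemma \ref{lem.hardy} gives
$$
  L^{1.98}\,\E[g^21_{\{N^*>0\}}]\le L^{1.986}\cD(g)+\E\big[g^2(1+L^31_{\{X\text{ not sparse}\}})\big],
$$
and \eqref{main} follows with $C_0=C_1+1$. Since $\kappa=0$ typically and $\E\kappa^4\le L^C$,
H\"older's inequality shows that $\|\kappa\|_{L^2(\nu)}\le L^Ce^{-5n/4}\le e^{-n}$. This proves
Proposition \ref{prop.main}.

\subsection{The killed evolution}

Let $n(t)=2e^{C_0t}L^{1.01}$, which is at most $L^{1.015}$ on $[0,T]$ for large $L$, and let
$\kappa_t$ be the corresponding function from Proposition \ref{prop.main}. On each $\Omega_N$,
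we solve \eqref{fp} with the additional term $-\int\kappa_t\Phi\,p\,dx$ on the right-hand side
and with the initial datum $\mu_0$. Writing the solution as $f_t\nu_t$, the equation reads
\begin{equation}\label{killed}
  \frac d{dt}\int_{\Omega_N}\Phi f_t\,d\nu_t=\int_{\Omega_N}\Big(\sum_{x\in X}
  \big(\beta(x)f_t-L^2\na_xf_t\big)\cdot\na_x\Phi-\kappa_tf_t\Phi\Big)d\nu_t .
\end{equation}
For fixed $N$, the functions $\beta$, $\kappa_t$, $\na\log\nu_t$, and $\pa_t\log\nu_t$ are
bounded. The linear variational theory therefore provides a unique solution
$f\in L^2(0,T;H^1(\Omega_N,\nu_0))\cap C([0,T];L^2(\Omega_N,\nu_0))$, and the weak maximum
principle gives $0\le f_t\nu_t\le\mu_t$. The energy identity and \eqref{main} with
$g=f_t1_{\Omega_N}$ show that
$$
  \frac d{dt}\E g^2=-2L^2\cD(g)-2\E[\kappa_tg^2]
  +\E\Big[\sum_{x\in X}\beta(x)\cdot\na_xg^2-g^2\pa_t\log\nu_t\Big]\le C_0n(t)\,\E g^2 .
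$$
We integrate, use $C_0n=n'$, and sum over $N$. By \eqref{hp.3}, we obtain
$\|f_t\|_{L^2(\nu_t)}\le e^{n(t)/2}$. The test function $\Phi=1$ in \eqref{killed} shows that
the nonnegative measure $\mu_t-f_t\nu_t$ has the mass
$$
  \int_0^t\int\kappa_\sigma f_\sigma\,d\nu_\sigma\,d\sigma\le\int_0^te^{-n(\sigma)/2}d\sigma
  \le T\exp(-L^{1.01}).
$$
Since $\int_{\mathcal A}f_t\,d\nu_t\le e^{n(t)/2}\nu_t(\mathcal A)^{1/2}$, Theorem
\ref{thm.comp} follows.


\section{Proof of Theorem \ref{thm.hydro}}\label{sec.hydro}

Let $Z=\sum_{x\in X}\phi(x/L)$. By \eqref{lda}, $\E Z=L^3\int\phi\rho(t)\,dy+O(L^2)$. If $G$
is the support of $\phi(\cdot/L)$, then $|D_xZ|$ is bounded by the weight
$w(x)=\sup|\phi|\,e^{-\dist(x,G)}$, and $\|w\|_{L^2}^2\le CL^3$. Lemma \ref{lem.stein} implies
that the event $\mathcal A$ in Theorem \ref{thm.hydro} satisfies
$$
  \nu_t(\mathcal A)\le\nu_t\big(|Z-\E Z|>L^{2.01}/2\big)\le2\exp(-cL^{1.02}),
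$$
uniformly in $t\in[0,T]$. Theorem \ref{thm.comp} now gives $\mu_t(\mathcal A)\le e^{-L}$ for
large $L$.


\section{Extensions}\label{sec.ext}

{\em Initial data of small entropy.} Hypothesis \eqref{hp.3} may be replaced by the condition
that the relative entropy $\mathcal H$ of $\mu_0$ with respect to $\nu_0$ is $o(L^{1.01})$.
Indeed, the event $\{d\mu_0/d\nu_0>\exp(L^{1.01})\}$ has $\mu_0$-probability at most
$(\mathcal H+1)L^{-1.01}$, and $\mu_0$ conditioned on its complement satisfies \eqref{hp.3}.
By linearity, Theorem \ref{thm.hydro} remains true with $o(1)$ in place of $e^{-L}$.

{\em Local observables.} Let $F$ be a bounded function of the points in a bounded set, and let
$F_c$ be its translate by $c\in\Z^3$. The argument of Section \ref{sec.hydro} applies to
$Z=\sum_c\phi(c/L)F_c$. It shows that $L^{-3}Z$ is within $L^{-0.99}$ of its $\nu_t$-expectation,
except on an event of $\mu_t$-probability $e^{-L}$. In this sense, local equilibrium is
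propagated.

{\em Limits of the method.} We use the smallness of the density throughout, and we make no claim
about dense suspensions. The proof of Lemma \ref{lem.hardy} needs a highest cluster with free
space above it. It does not apply to a torus or a bounded container, where a jammed structure
might be supported by periodicity or by the walls. In dimension $d\ge4$, the entropy scale
$L^{d-2}$ is at least $L^2$, and the errors due to big clusters can no longer be absorbed by the
Dirichlet form in this way.


\begin{appendix}
\section{Smooth solutions to the macroscopic equation}\label{sec.app}

We verify the first claim of Remark \ref{rem.ex}. In terms of $\psi$, equation \eqref{cont} reads
$$
  \pa_t\psi=D(\psi)(\Delta\psi-\diver E)+\na\psi\cdot(\na\psi-E),\qquad
  D(\psi)=\frac{R(e^\psi)}{e^\psi R'(e^\psi)} .
$$
For $e^\psi\le z_*$, the coefficient $D$ is an analytic function of $e^\psi$ which is close to
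one. We extend it to $\R$ as a smooth function with values in $[1/2,2]$ and bounded derivatives,
and we extend $R$ accordingly. Then $u=\psi-\psi^0$ has to solve a uniformly parabolic
quasilinear equation with zero initial datum. Its principal part can be written in divergence
form, and its lower-order term grows at most quadratically in $\na u$ and is bounded for
$\na u=0$. The coefficients are smooth, with bounds that are uniform in $(t,y)$. By
\cite[Chapter V, Theorem 8.1]{LSU68}, such a Cauchy problem has a bounded solution in a parabolic
H\"older class $C^{1+\sigma/2,2+\sigma}([0,T]\times\R^3)$, and the Schauder estimates bound all
higher derivatives. This gives \eqref{hp.1} and the decay in \eqref{hp.2}. Finally, the bounded
function $\rho=R(e^\psi)$ solves
$$
  \pa_t\rho=\diver(D(\psi)\na\rho)-E\cdot\na\rho-\rho\diver E .
$$
The maximum principle and \eqref{small} yield $\rho\le R(z_*)$. Hence, $e^\psi\le z_*$, and the
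extension of $D$ plays no role.
\end{appendix}


\begin{thebibliography}{22}

\bibitem{BBC21} M.~Bruna, M.~Burger, and J.~A.~Carrillo. Coarse graining of a Fokker-Planck
equation with excluded volume effects preserving the gradient-flow structure.
{\em Europ. J. Appl. Math.} 32 (2021), 711-745.

\bibitem{BrCh12} M.~Bruna and S.~J.~Chapman. Excluded-volume effects in the diffusion of hard
spheres. {\em Phys. Rev. E} 85 (2012), 011103.

\bibitem{Cha07} S.~Chatterjee. Stein's method for concentration inequalities.
{\em Probab. Theory Related Fields} 138 (2007), 305-321.

\bibitem{Che93} Z.-Q.~Chen. On reflecting diffusion processes and Skorokhod decompositions.
{\em Probab. Theory Related Fields} 94 (1993), 281-315.

\bibitem{DeCo22} R.~C.~Dennis and E.~I.~Corwin. Dionysian hard sphere packings are mechanically
stable at vanishingly low densities. {\em Phys. Rev. Lett.} 128 (2022), 018002.

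\bibitem{FLR20} F.~Flandoli, M.~Leocata, and C.~Ricci. On the macroscopic limit of Brownian
particles with local interaction. {\tt arXiv:2006.01781}, 2020.

\bibitem{GNP23} N.~Gavish, P.~Nyquist, and M.~Peletier. Large deviations and gradient flows for
the Brownian one-dimensional hard-rod system. {\em Potential Anal.} 58 (2023), 71-121.

\bibitem{JaMe18} M.~Jara and O.~Menezes. Non-equilibrium fluctuations of interacting particle
systems. {\tt arXiv:1810.09526}, 2018.

\bibitem{Kah12} M.~Kahle. Sparse locally-jammed disk packings. {\em Ann. Comb.} 16 (2012),
773-780.

\bibitem{Kar68} J.~Karaganis. On the cube of a graph. {\em Canad. Math. Bull.} 11 (1968), 295-296.

\bibitem{LSU68} O.~Lady\v{z}enskaja, V.~Solonnikov, and N.~Ural'ceva. {\em Linear and
Quasi-linear Equations of Parabolic Type}. Amer. Math. Soc., Providence, 1968.

\bibitem{PoUe09} S.~Poghosyan and D.~Ueltschi. Abstract cluster expansion with applications to
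statistical mechanical systems. {\em J. Math. Phys.} 50 (2009), 053509.

\bibitem{Ric07} T.~Richthammer. Translation-invariance of two-dimensional Gibbsian point
processes. {\em Commun. Math. Phys.} 274 (2007), 81-122.

\bibitem{Ros84} H.~Rost. Diffusion de sph\`eres dures dans la droite r\'eelle: comportement
macroscopique et \'equilibre local. In: {\em S\'eminaire de Probabilit\'es XVIII}, Lecture Notes
Math. 1059, pp.~127-143. Springer, Berlin, 1984.

\bibitem{Rue69} D.~Ruelle. {\em Statistical Mechanics: Rigorous Results}. Benjamin, New York, 1969.

\bibitem{SaTa86} Y.~Saisho and H.~Tanaka. Stochastic differential equations for mutually
reflecting Brownian balls. {\em Osaka J. Math.} 23 (1986), 725-740.

\bibitem{ScSt14} D.~Schuhmacher and K.~Stucki. Gibbs point process approximation: total variation
bounds using Stein's method. {\em Ann. Probab.} 42 (2014), 1911-1951.

\bibitem{Spo86} H.~Spohn. Equilibrium fluctuations for interacting Brownian particles.
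{\em Commun. Math. Phys.} 103 (1986), 1-33.

\bibitem{Spo91} H.~Spohn. {\em Large Scale Dynamics of Interacting Particles}. Springer, Berlin,
1991.

\bibitem{Uch00} K.~Uchiyama. Pressure in classical statistical mechanics and interacting Brownian
particles in multi-dimensions. {\em Ann. Henri Poincar\'e} 1 (2000), 1159-1202.

\bibitem{Var91} S.~R.~S.~Varadhan. Scaling limits for interacting diffusions.
{\em Commun. Math. Phys.} 135 (1991), 313-353.

\bibitem{Yau91} H.-T.~Yau. Relative entropy and hydrodynamics of Ginzburg-Landau models.
{\em Lett. Math. Phys.} 22 (1991), 63-80.

\end{thebibliography}
\end{document}
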